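\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fdem}{\hspace*{\fill}$\Box$\par\medskip}
\newcommand{\head}[1]{\par\medskip\noindent{\bf #1}}
\newcommand{\pf}{\par\smallskip\noindent{\it Proof. }}
\numberwithin{equation}{section}

\begin{document}

\begin{center}{\large\bf THE SPEED OF BIASED RANDOM WALKS ON GALTON-WATSON TREES IS SMOOTH BUT NOT ANALYTIC}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\bf Abstract.} {\small\it Lyons, Pemantle and Peres asked whether the speed of the $\lambda$-biased random walk on a Galton-Watson tree is a real-analytic function of $\lambda$. We show that the answer is negative: for almost every offspring law on $\{1,\ldots,N\}$, $N\geq16$, analyticity fails at $\lambda=1$. On the other hand, if the offspring law has moments of all orders, the speed is infinitely differentiable on the whole ballistic interval, with or without leaves. The proofs rest on the action of the conductance equation on a chain of Banach spaces, as in the Keller-Liverani form of the spectral method.}

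\begin{center}{\bf CONTENTS}\end{center}
\noindent 1. Introduction, setting and notations\\
2. The conductance and the speed\\
3. A uniform bound for the resolvents\\
4. Regularity of the law of the conductance\\
5. Regularity of the speed\\
6. Analyticity with respect to the offspring law\\
7. Application to trees with offspring numbers $1$ and $d$

\section{Introduction, setting and notations}

Let $T$ be a Galton-Watson tree with offspring law $p=(p_k)_{k\geq0}$, generating function $f$, mean $m\in(1,\infty)$ and extinction probability $q$. Let $\lambda>0$. From a non-root vertex with $k$ children, the $\lambda$-biased random walk $(X_n)_n$ moves to the parent with probability $\lambda/(\lambda+k)$, and to each child with probability $1/(\lambda+k)$. From the root it moves to a uniformly chosen child.

On the survival event, the walk is transient if and only if $\lambda<m$ \cite{lyons}, and $|X_n|/n$ converges almost surely to a deterministic speed $v(\lambda)=v(\lambda,p)$ \cite{lpp96}. The speed is positive exactly on $(\lambda_c,m)$, where $\lambda_c=f'(q)$ if $p_0>0$ and $\lambda_c=0$ if $p_0=0$. Two properties of $v$ on this interval are studied here:

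\smallskip
\indent $\bullet$ the existence of derivatives of all orders,\\
\indent $\bullet$ real analyticity.
\smallskip

On the $d$-ary tree one has $v(\lambda)=(d-\lambda)/(d+\lambda)$. For random trees, $v(1)$ was computed in \cite{lpp95}, and A\"{\i}d\'ekon \cite{aid} expressed $v(\lambda)$ through the law of the conductance, which is not explicit. In their list of problems \cite[Section 2]{lpp97}, Lyons, Pemantle and Peres asked whether $v$ is monotone when $p_0=0$, and whether it is real-analytic. Much of the later work concerns the first question (see for instance \cite{bfs}) or the behaviour at $\lambda=m$ \cite{bhoz}. On regularity, the best result known to us is due to Bowditch and Tokushige \cite{bt}. They used regeneration times to prove that, under an exponential moment condition, $v$ is differentiable on $(\sqrt{\lambda_c},m)$.

We answer the second question. The only moment condition we need is

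\smallskip\noindent (M) \quad $\sum_k k^np_k<\infty$ for every $n\geq1$.

\head{Theorem 1.1.} {\it Assume (M), and set $k_0=\max(1,\min\{k:p_k>0\})$. Then $v$ is of class $C^\infty$ on $(\lambda_c,m)$, and it is real-analytic on $(\lambda_c,k_0)$.}

\head{Theorem 1.2.} {\it Let $J$ be a finite set of nonnegative integers containing $1$ and some $d\geq16$. For Lebesgue-almost every supercritical offspring law $p$ supported in $J$, the function $v(\cdot,p)$ is not real-analytic at $\lambda=1$. More precisely, the laws for which it is analytic at $1$ form a pluripolar subset of $\{p\in\C^J:\sum_k p_k=1\}$.}

\head{Example.} Let each vertex have one child with probability $\eps$ and $16$ children otherwise. For all $\eps\in(0,1)$ outside a set of Hausdorff dimension zero, the speed is $C^\infty$ on $(0,m)$ and analytic on $(0,1)$, and it is not analytic at $1$.

\medskip
The proof does not say which laws are exceptional, and the bound $16$ comes from a crude estimate (Lemma 7.2). We make no claim on monotonicity, or on analyticity at points $\lambda>k_0$.

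The method has two parts.

\smallskip\noindent (A) The law of the conductance solves a fixed point equation, and differentiating this equation in $\lambda$ causes a loss of regularity. Herv\'e and P\`ene \cite[Section 7]{hp} met the same difficulty for the Fourier kernels of unbounded functionals of Markov chains. They bounded the resolvents uniformly on each space of a chain, by the theorem of Keller and Liverani \cite{kl}, and then differentiated them from one space to a larger one (see also \cite{gl}, and \cite{sedro} for nonlinear equations). We follow this procedure, with a chain of convolution algebras indexed by the opening of a sector.

\smallskip\noindent (B) On a single space of the chain, the equation depends analytically on $p$. By the argument of Bernstein and Siciak on separately analytic functions \cite{siciak}, analyticity in $\lambda$ for a non-pluripolar set of laws would force joint analyticity near the $d$-ary tree. We rule this out by showing that long paths of unary vertices create poles which accumulate at $\lambda=1$. That rare regions can destroy analyticity while preserving smoothness is an idea going back to Griffiths \cite{grif}.

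\head{Probabilistic setting.} We give the root $o$ an extra parent $o_*$, and we use the same transition rule at $o$ as elsewhere. The {\it conductance} $\beta$ is the probability, given $T$, that the walk started at $o$ never visits $o_*$. If $\beta_1,\ldots,\beta_\nu$ are the conductances of the subtrees of the children of $o$, then
$$({\rm R})\qquad\qquad \beta=\phi_\lambda(\beta_1+\cdots+\beta_\nu),\qquad \phi_\lambda(x)=\frac{x}{\lambda+x}.$$
Moreover $\beta$ is the decreasing limit of the numbers $\beta^{(n)}$ obtained by running (R) from the value $1$ in generation $n$. So $\beta$ increases with the tree and decreases with $\lambda$. For $\lambda<m$ it is almost surely positive on survival. We write $\mu_\lambda=\mu_{\lambda,p}$ for its law given survival.

\head{Functional setting.} For $0<\theta\leq\pi/2$, let $S_\theta=\{x\in\C\setminus\{0\}:|\arg x|<\theta\}$, and let $H_\theta$ be the space of bounded holomorphic functions on $S_\theta$, with the supremum norm. For a finite complex measure $a$ on $S_\theta$, set
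$$\|a\|_\theta=\sup\{|a(g)|:g\in H_\theta,\ \|g\|_\infty\leq1\}.$$
Let $\cB_\theta$ be the separated completion for this seminorm, and let $\cB^0_\theta$ be the subspace where $a(1)=0$. Probability measures have norm $1$. For $\theta<\theta'$ there is a natural contraction $\cB_\theta\to\cB_{\theta'}$. It commutes with all the operations below, and we omit it from the notation. We use three elementary facts.

\smallskip\noindent (F1) By the Cauchy estimates, $x\mapsto\delta_x$ is holomorphic from $S_\theta$ to $\cB_\theta$. Every measure is a Bochner integral of Dirac masses. So these span a dense subspace, and the dual of $\cB_\theta$ is $H_\theta$. The unit ball of $H_\theta$ is locally equicontinuous, so weak convergence of probabilities on $(0,1]$ implies convergence in $\cB_\theta$.

\smallskip\noindent (F2) The sector is stable under addition. If $\|g\|_\infty\leq1$, then $x\mapsto b(g(x+\cdot))$ is holomorphic and bounded by $\|b\|_\theta$. Hence $\|a*b\|_\theta\leq\|a\|_\theta\|b\|_\theta$, and $\cB_\theta$ is a commutative Banach algebra. We write $f(a)=\sum_k p_ka^{*k}$ and $f'(a)=\sum_k kp_ka^{*(k-1)}$, where $a^{*0}$ is an adjoined unit.

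\smallskip\noindent (F3) Let $\Phi_\lambda$ be the push-forward by $\phi_\lambda$. Since $1/\phi_\lambda(x)=1+\lambda/x$, it is a contraction of $\cB_\theta$ for $\lambda>0$. By (F1) it is strongly continuous in $\lambda$. If $\theta<\theta'$ and $|\arg\lambda|<\theta'-\theta$, it is a contraction from $\cB_\theta$ to $\cB_{\theta'}$. This bounded family is weakly holomorphic in $\lambda$, hence holomorphic in operator norm.

\head{Plan of the paper.} Section 2 reduces the study of $v$ to that of $\mu_\lambda$. Procedure (A) is carried out in Sections 3 and 4, and Theorem 1.1 is proved in Section 5. Sections 6 and 7 contain the two steps of (B), which together give Theorem 1.2.

\section{The conductance and the speed}

\noindent{\bf Theorem} (A\"{\i}d\'ekon \cite{aid}). {\it Let $\nu$ have law $p$, and let $\beta_0,\beta_1,\ldots$ be independent copies of $\beta$, independent of $\nu$. For $\lambda_c<\lambda<m$, with the convention $0/0=0$,}
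$$v(\lambda)=\E\Big[\frac{(\nu-\lambda)\beta_0}{\lambda-1+\sum_{i=0}^\nu\beta_i}\Big]\Big/\E\Big[\frac{(\nu+\lambda)\beta_0}{\lambda-1+\sum_{i=0}^\nu\beta_i}\Big].$$

Set $Y_\lambda(x)=x/(\lambda-1+x)$ and $y_j=y_j(\lambda)=\mu_\lambda^{*j}(Y_\lambda)$. By exchangeability,
\begin{equation}\label{speed}
v(\lambda)=\frac{\sum_kp_k\frac{k-\lambda}{k+1}\,\bar y_{k+1}}{\sum_kp_k\frac{k+\lambda}{k+1}\,\bar y_{k+1}},\qquad
\bar y_n=\sum_{j=1}^n\binom nj(1-q)^jq^{n-j}y_j.
\end{equation}
Finite subtrees have zero conductance. So $\mu_{\lambda,p}=\mu_{\lambda,p^*}$, where
$$p^*_k=\sum_{n\geq k}p_n\binom nk(1-q)^{k-1}q^{n-k}\qquad(k\geq1)$$
is the offspring law of the subtree of vertices with infinitely many descendants. This law has mean $m$, satisfies (M) if $p$ does, and has $p_0^*=0$ and $p_1^*=f'(q)$.

The term $y_1$ occurs in (\ref{speed}) only if $p_0>0$. In that case we use the identity
\begin{equation}\label{conj}
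Y_\lambda\circ\phi_\lambda=\lambda^{-1}Y_\lambda .
\end{equation}
Summing over the generation $\ell$ of the first vertex with at least two children gives
$$y_1=\sum_{\ell\geq0}(p_1^*)^\ell\lambda^{-\ell-1}\sum_{k\geq2}p_k^*y_k=\frac{1}{\lambda-\lambda_c}\sum_{k\geq2}p_k^*y_k.$$

Call {\it admissible sum} a function $F=\sum_{j\geq2}w_jy_j$, where $w_j\geq0$ and $\sum_j j^nw_j<\infty$ for all $n$. Under (M), the numerator and the (positive) denominator in (\ref{speed}) are finite combinations of admissible sums. The coefficients are rational in $\lambda$, with no pole in $(\lambda_c,m)$. It is therefore enough to prove the regularity stated in Theorem 1.1 for admissible sums.

{\it From here to the end of Section 5 we replace $p$ with $p^*$, so that $p_0=0$, and we assume (M).} Then (R) reads
$$({\rm E})\qquad\qquad \mu_\lambda=\Phi_\lambda f(\mu_\lambda).$$
Uniqueness for such equations is classical (see \cite[Section 4]{lpp97}). We include a proof of the form we need.

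\head{Lemma 2.1.} {\it For $0<\lambda<m$, the law $\mu_\lambda$ is the only probability on $(0,1]$ solving (E). The map $\lambda\mapsto\mu_\lambda$ is continuous into every $\cB_\theta$. So is $(\lambda,p)\mapsto\mu_{\lambda,p}$, when $p$ ranges over the laws on a fixed finite set.}

\pf Let $\mu'$ be a solution. By Kolmogorov's extension theorem, there are variables $(\beta'_u)_{u\in T}$ satisfying (R) at every vertex, such that those of generation $n$ are independent with law $\mu'$ given the first $n$ generations of $T$. Set $V(o_*)=1$ and $V(u)=(1-\beta'_u)V(\mbox{parent of }u)$. By (R), $V$ is harmonic on $T$. So $V(X_n)$, stopped at $o_*$, is a bounded martingale.

On the event that $o_*$ is never visited, let $u_n$ be the first visited vertex of generation $n$. If the martingale has a positive limit, then $\beta'_{u_n}\to0$. But the path up to $u_n$ uses only the first $n$ generations. By Fatou's lemma, this event has annealed probability at most $\mu'((0,\eta])$ for every $\eta>0$, so it is negligible. Hence $V(o)$ is the probability of visiting $o_*$, that is, $\beta_o'=\beta$.

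For parameters close to $(\lambda,p)$, the conductance stochastically dominates that of $(\lambda+\eta,(1-\eta)p+\eta\delta_1)$. The latter is positive for small $\eta$. The laws are thus tight in $(0,1]$, and their limit points solve (E). We conclude by uniqueness and (F1). \fdem

\noindent{\bf Lemma 2.2.} {\it We have $\beta\geq1-\lambda$. For every $A\geq1$, $\E[\beta^{-A}]$ is bounded for $\lambda$ in some neighbourhood of $1$.}

\pf The first claim follows from $\phi_\lambda(1-\lambda)=1-\lambda$, by induction on the approximations $\beta^{(n)}$. By convexity, $1/\beta\leq1+\lambda\nu^{-2}\sum_i1/\beta_i$. Hence
$$\|1/\beta^{(n+1)}\|_{L^A}\leq1+\lambda\,\|1/\nu\|_{L^A}\,\|1/\beta^{(n)}\|_{L^A},$$
and $\|1/\nu\|_{L^A}<1$. \fdem

\section{A uniform bound for the resolvents}

The linearization of (E) is the operator
$$L_\lambda a=\Phi_\lambda\big(f'(\mu_\lambda)*a\big)=p_1\Phi_\lambda a+K_\lambda a,\qquad K_\lambda a=\Phi_\lambda(\zeta_\lambda*a).$$
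Here $\zeta_\lambda=\sum_{k\geq2}kp_k\mu_\lambda^{*(k-1)}$ is a finite positive measure on $(0,\infty)$. All these operators preserve $\cB^0_\theta$. On a single space, we only know that $L_\lambda$ is strongly continuous in $\lambda$. The next statement plays the role that the Keller-Liverani theorem plays in \cite{hp}.

\head{Proposition 3.1.} {\it For $0<\lambda<m$, the operator $\Id-L_\lambda$ is invertible on $\cB^0_\theta$. The norm of $R_\lambda=(\Id-L_\lambda)^{-1}$ is bounded on compact subsets of $(0,m)$.}

\head{Example} (the $d$-ary tree). Here $\mu_\lambda=\delta_{\beta_*}$ with $\beta_*=1-\lambda/d$. So $L_\lambda=d\,\psi_*$, where $\psi(x)=\phi_\lambda(x+(d-1)\beta_*)$. The M\"obius map $\psi$ fixes $\beta_*$ and $1-d$, and
\begin{equation}\label{psi}
\frac{\psi(x)-\beta_*}{\psi(x)+d-1}=\frac{\lambda}{d^2}\;\frac{x-\beta_*}{x+d-1}.
\end{equation}
Thus $\psi^n(S_\theta)$ lies within $O((\lambda/d^2)^n)$ of $\beta_*$. The spectral radius of $L_\lambda$ on $\cB_\theta^0$ is therefore at most $\lambda/d<1$.

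\medskip
The proposition will follow from two lemmas.

\head{Lemma 3.2.} {\it The operator $K_\lambda$ is compact on $\cB_\theta$, and it is continuous in $\lambda$ for the operator norm.}

\pf The adjoint is $K_\lambda^*g(x)=\int g(\phi_\lambda(x+s))\,\zeta_\lambda(ds)$. The part $s<\eta$ of the integral has norm at most $\zeta_\lambda((0,\eta))$, which tends to $0$ with $\eta$. The remaining part involves only the values of $g$ on $\phi_\lambda(\eta+S_\theta)$. This set is relatively compact in $S_\theta$, because $\phi_\lambda(\infty)=1$. Compactness follows from Montel's theorem.

As $\lambda'\to\lambda$, we have $\phi_{\lambda'}\to\phi_\lambda$ uniformly on $\eta+S_\theta$. So the same splitting shows that $a\mapsto(\Phi_{\lambda'}-\Phi_\lambda)(\zeta_\lambda*a)$ tends to $0$ in operator norm. Finally $\|\zeta_{\lambda'}-\zeta_\lambda\|_\theta\to0$ by Lemma 2.1. \fdem

\noindent{\bf Lemma 3.3.} {\it Suppose that $p$ is not a Dirac mass. If $g\in H_\theta$ and $g-L_\lambda^*g$ is constant, then $g$ is constant.}

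\pf The function $w(x)=x|g'(x)|$ is bounded on $(0,\infty)$, by the Cauchy estimates. Write $Z_k=x+\beta_2+\cdots+\beta_k$ and $\phi=\phi_\lambda$. We differentiate the relation and use $\phi'(x)=\phi(x)(1-\phi(x))/x$. This gives
$$w(x)\leq\sum_kkp_k\,\E\Big[\frac{x}{Z_k}\,\big(1-\phi(Z_k)\big)\,w(\phi(Z_k))\Big].$$
Now integrate in $x=\beta_1$. By exchangeability, $k\beta_1/Z_k$ may be replaced with $1$. So (E) yields $\E[w(\beta)]\leq\E[(1-\beta)w(\beta)]$. Since $\beta>0$, the derivative $g'$ vanishes on the support of $\mu_\lambda$ in $(0,1]$.

This support contains two distinct points $a$ and $b$, because $p$ is not a Dirac mass. Choose $k\geq2$ with $p_k>0$. The increasing map $x\mapsto\phi(x+(k-1)a)$ preserves the support and has only one positive fixed point. So one of $a,b$ has an infinite orbit. This orbit accumulates at a point of $(0,1]$, and therefore $g'=0$. \fdem

\noindent{\it Proof of Proposition 3.1.} The operator $U_\lambda=(\Id-p_1\Phi_\lambda)^{-1}$ has norm at most $1/(1-p_1)$, and it is strongly continuous in $\lambda$. By Lemma 3.2, $\Id-L_\lambda=U_\lambda^{-1}(\Id-U_\lambda K_\lambda)$ is Fredholm of index zero on $\cB^0_\theta$. The dual of this space is $H_\theta/\C$. So invertibility follows from Lemma 3.3 and the example.

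In the identity
$$U_{\lambda'}K_{\lambda'}-U_\lambda K_\lambda=U_{\lambda'}(K_{\lambda'}-K_\lambda)+(U_{\lambda'}-U_\lambda)K_\lambda,$$
both terms tend to $0$ in norm as $\lambda'\to\lambda$, the second one because $K_\lambda$ is compact. Hence $R_\lambda=(\Id-U_\lambda K_\lambda)^{-1}U_\lambda$ is locally bounded. \fdem

\section{Regularity of the law of the conductance}

\noindent{\bf Proposition 4.1.} {\it For every $\theta$, the map $\lambda\mapsto\mu_\lambda$ is of class $C^\infty$ from $(0,m)$ to $\cB_\theta$.}

\medskip
We say that a family of operators is {\it of order $n$} if, for all $\theta<\theta'$, it is $C^n$ in $\lambda$ for the operator norm from $\cB_\theta$ to $\cB_{\theta'}$ (or from $\cB^0_\theta$ to $\cB^0_{\theta'}$). A product of families of order $n$ is of order $n$, as one sees by inserting an intermediate angle. By (F3), $\Phi_\lambda$ and its derivative $\dot\Phi_\lambda$ are of every order. The next lemma is the argument of \cite[Appendix A]{hp} in the present setting.

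\head{Lemma 4.2.} {\it If $L_\lambda$ is of order $n$, then so is $R_\lambda$.}

\pf We have $R_{\lambda'}-R_\lambda=R_{\lambda'}(L_{\lambda'}-L_\lambda)R_\lambda$. With Proposition 3.1, this shows that $R_\lambda$ is of order $0$. If $n\geq1$, divide by $\lambda'-\lambda$ and choose $\theta<\theta''<\theta'$. The difference quotient of $L$ converges from $\cB^0_\theta$ to $\cB^0_{\theta''}$, and $R_{\lambda'}\to R_\lambda$ from $\cB^0_{\theta''}$ to $\cB^0_{\theta'}$. Hence $\dot R_\lambda=R_\lambda\dot L_\lambda R_\lambda$. So if $R_\lambda$ is of order $j<n$, it is of order $j+1$. \fdem

\noindent{\it Proof of Proposition 4.1.} Subtracting the equations (E) at $\lambda'$ and $\lambda$ gives
$$(\Id-L_{\lambda,\lambda'})(\mu_{\lambda'}-\mu_\lambda)=(\Phi_{\lambda'}-\Phi_\lambda)f(\mu_{\lambda'}),$$
where
$$L_{\lambda,\lambda'}a=\Phi_\lambda\Big(\sum_kp_k\sum_{i+j=k-1}\mu_\lambda^{*i}*\mu_{\lambda'}^{*j}*a\Big).$$
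By Lemma 2.1, as $\lambda'\to\lambda$ we have $L_{\lambda,\lambda'}\to L_\lambda$ in norm on $\cB^0_\theta$, and $f(\mu_{\lambda'})\to f(\mu_\lambda)$ in $\cB_{\theta/2}$. So $\mu_\lambda$ is differentiable in $\cB_\theta$, with
\begin{equation}\label{deriv}
\dot\mu_\lambda=R_\lambda\dot\Phi_\lambda f(\mu_\lambda).
\end{equation}

Suppose that $\mu_\lambda$ is $C^n$ in every $\cB_\theta$, which is true for $n=0$. Since $\|\mu_\lambda\|_\theta=1$, the derivatives of $\mu_\lambda^{*k}$ up to order $n$ are $O(k^n)$, locally uniformly in $\lambda$. By (M), $f(\mu_\lambda)$ and $f'(\mu_\lambda)$ are then $C^n$. So $L_\lambda$ is of order $n$, and so is $R_\lambda$ by Lemma 4.2. Formula (\ref{deriv}) shows that $\mu_\lambda$ is $C^{n+1}$ in every $\cB_\theta$. \fdem

\section{Regularity of the speed}

Let $F=\sum_{j\geq2}w_jy_j$ be an admissible sum. We write $F(\lambda)=\xi_\lambda(Y_\lambda)$, with $\xi_\lambda=\sum_j w_j\mu_\lambda^{*j}$. By Proposition 4.1, $\xi_\lambda$ is $C^\infty$ in $\cB_{\pi/2}$. The function $Y_\lambda$ has its pole in the sector when $\lambda<1$, so three cases are needed.

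\head{Lemma 5.1.} {\it $F$ is $C^\infty$ on $(1,m)$, and $F^{(n)}(\lambda)=O((\lambda-1)^{-n})$ as $\lambda\downarrow1$.}

\pf On $S_{\pi/2}$ we have $|\lambda-1+x|\geq\max(|x|,\lambda-1)$. Hence $Y_\lambda$ is $C^\infty$ in $H_{\pi/2}$, with $\|\partial_\lambda^nY_\lambda\|_\infty\leq n!\,(\lambda-1)^{-n}$. \fdem

\noindent{\bf Lemma 5.2.} {\it The restriction of $F$ to $(0,1)$ extends holomorphically to the unit disc, with $|F(\lambda)|\leq C/(1-|\lambda|)$. If $p_k=0$ for all $k<k_0$, then $F$ is also analytic on $(0,k_0)$.}

\pf Let $|\lambda|<1$. To a value $x$ associate $\gamma=x/(1-\lambda)$, so that $1/Y_\lambda(x)=1-1/\gamma$. The condition $|1-1/\gamma|<1$ means ${\rm Re}\,\gamma>1/2$, so it is stable under addition. By (\ref{conj}), applying $\phi_\lambda$ multiplies $1-1/\gamma$ by $\lambda$. The initial value $x=1$ has $1-1/\gamma=\lambda$. Hence all the approximations $\beta^{(n)}$ satisfy $|1-1/\gamma|\leq|\lambda|$.

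By Vitali's theorem, $\beta$ extends holomorphically to the disc, with ${\rm Re}\,\gamma\geq1/(1+|\lambda|)$. For $j\geq2$ we get
$$|Y_\lambda(\beta_1+\cdots+\beta_j)|=\Big|1+\frac1{\gamma_1+\cdots+\gamma_j-1}\Big|\leq\frac2{1-|\lambda|}.$$
Taking expectations proves the first claim.

Now let $1\leq\lambda_0<k_0$ and $0<\eta<1-\lambda_0/k_0$. The map $\phi_{\lambda_0}$ sends $\{{\rm Re}\,x\geq k_0\eta\}$ into a compact subset of $\{{\rm Re}\,x>\eta\}$. The same holds for complex $\lambda$ near $\lambda_0$. So $\beta$ extends holomorphically there, with ${\rm Re}\,\beta\geq\eta$. Since $Y_\lambda$ is uniformly bounded on $\{{\rm Re}\,x\geq2\eta\}$ for such $\lambda$, the second claim follows. \fdem

\noindent{\bf Lemma 5.3.} {\it For every $N$, there is a polynomial $P_N$ such that $F(\lambda)=P_N(\lambda)+O(|\lambda-1|^N)$ as $\lambda\to1$.}

\pf We expand
$$Y_\lambda(x)=\sum_{i=0}^{N-1}\frac{(1-\lambda)^i}{x^i}+\frac{(1-\lambda)^N}{x^{N-1}(\lambda-1+x)}.$$
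Take $x=\beta_1+\cdots+\beta_j$ with $j\geq2$. By Lemma 2.2, both $x$ and $\lambda-1+x$ are at least $\beta_1$, and the remainder has expectation $O(|\lambda-1|^N)$, uniformly in $j$. It remains to show that, for $1\leq i<N$, the function
$$\xi_\lambda(x^{-i})=\frac1{(i-1)!}\int_0^\infty t^{i-1}u_t(\lambda)\,dt,\qquad u_t(\lambda)=\xi_\lambda(e^{-tx}),$$
is $C^N$ near $1$.

The functions $e^{-tx}$ lie in the unit ball of $H_{\pi/2}$. So each derivative of $u_t$ is bounded near $1$, uniformly in $t$. By Lemma 2.2, $u_t=O(t^{-A})$ on a neighbourhood of $1$ depending on $A$. On this neighbourhood, the interpolation inequality
$$\|u\|_{C^N}\leq C\,\|u\|_{C^0}^{1/(N+1)}\,\|u\|_{C^{N+1}}^{N/(N+1)}$$
gives $\|u_t\|_{C^N}=O(t^{-A/(N+1)})$. It suffices to take $A>N(N+1)$. \fdem

\noindent{\it Proof of Theorem 1.1.} Only smoothness at $1$ remains to be proved. Fix $n$. By Lemmas 5.1 and 5.2 and the Cauchy estimates, $F^{(n+1)}(\lambda)=O(|\lambda-1|^{-n-2})$. On each of the two intervals $\delta\leq|\lambda-1|\leq2\delta$, interpolation and Lemma 5.3 give
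$$(F-P_N)^{(n)}=O\big(\delta^{N-n}+\delta^{(N-n(n+2))/(n+1)}\big).$$
For large $N$ this tends to $0$ with $\delta$. So $F$ is continuous at $1$, and every derivative of $F$ has a two-sided limit there. \fdem

\section{Analyticity with respect to the offspring law}

Let $J$ be as in Theorem 1.2, and let $\Sigma$ be the set of supercritical laws supported in $J$ (leaves are allowed again). For $n\geq1$, the set $\Sigma_n=\{p\in\Sigma:m\geq1+1/n\}$ is compact and convex, has nonempty relative interior, and contains $\delta_d$. Complex neighbourhoods are taken in $\{p\in\C^J:\sum_kp_k=1\}$.

\head{Proposition 6.1.} {\it Let $\Lambda=[1,1+\eta]$ with $0<\eta<1/n$. There is a bounded convex complex neighbourhood $\Omega$ of $\Sigma_n$ to which the functions $v(\lambda,\cdot)$, $\lambda\in\Lambda$, extend holomorphically, with a common bound.}

\pf First fix a leafless law $\bar p$ on a finite set, with mean larger than $1+\eta$. Write $\bar\mu=\mu_{\lambda,\bar p}$, and let $R_\lambda$ be the corresponding resolvent. For $\mu=\bar\mu+a$ with $a\in\cB^0_{\pi/2}$, equation (E) with parameter $p$ reads
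$$a=R_\lambda\Phi_\lambda\big[f_p(\bar\mu+a)-f_{\bar p}(\bar\mu)-f'_{\bar p}(\bar\mu)*a\big].$$
The bracket is a polynomial in $(p,a)$. By Proposition 3.1 and (F2), for complex $p$ close to $\bar p$, the right side is a contraction of a small ball, with all constants independent of $\lambda\in\Lambda$. Its fixed point is holomorphic in $p$. By Lemma 2.1, it equals $\mu_{\lambda,p}-\bar\mu$ when $p$ is a probability close to $\bar p$.

For $\lambda\geq1$ we have $|Y_\lambda|\leq1$ on $S_{\pi/2}$. So each $y_j$ extends holomorphically in $p$, with a bound independent of $\lambda\in\Lambda$.

Near a point of $\Sigma_n$, the number $q$ is a simple root of $f(s)=s$. Hence $q$ and $p^*$ are holomorphic in $p$. The denominator of (\ref{speed}) is bounded below on $\Lambda$ at this point, since the $y_j$ are positive and decrease with $\lambda\geq1$. It therefore stays away from $0$ for nearby complex $p$. This gives the extension near each point of $\Sigma_n$.

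By compactness we may use balls of a fixed radius, centred at the points of $\Sigma_n$. If two of them meet, their intersection is convex and contains a nonempty relatively open subset of $\Sigma_n$. So the extensions agree there. \fdem

\noindent{\bf Proposition 6.2.} {\it Let $\cA$ be the set of $p\in\Sigma$ such that $v(\cdot,p)$ is analytic at $1$. If $\cA$ is not pluripolar, then there is a holomorphic function near $(1,\delta_d)$ which equals $v(\lambda,p)$ for real $\lambda\geq1$ and $p\in\Sigma$.}

\pf A countable union of pluripolar sets is pluripolar. So there are $n$, $\eta<1/n$ and a non-pluripolar set $\cA'\subset\Sigma_n$ such that the functions $v(\cdot,p)$, $p\in\cA'$, extend holomorphically to $|\lambda-1|<2\eta$, with a common bound.

Take $\Lambda$ and $\Omega$ as in Proposition 6.1. By Vitali's theorem, the extension of $v$ to $\Lambda\times\Omega$ is continuous in $\lambda$. Let $c_j(p)$ be its Chebyshev coefficients on $\Lambda$. They are holomorphic on $\Omega$, and for some $C$,
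$$|c_j|\leq C\ \mbox{ on }\Omega,\qquad |c_j|\leq C\,2^{-j}\ \mbox{ on }\cA'.$$
The second bound is Bernstein's estimate for functions holomorphic in an ellipse.

Let $u^*$ be the upper regularization of the supremum of all plurisubharmonic functions that are $\leq0$ on $\Omega$ and $\leq-1$ on $\cA'$. Since $\cA'$ is not pluripolar, $u^*$ is negative everywhere on $\Omega$ \cite[Chapter 4]{klimek}. By its definition, $\log|c_j/C|\leq j\,u^*\log2$. Hence $c_j$ decays exponentially, uniformly near $\delta_d$. The Chebyshev series therefore converges on a complex neighbourhood of $\Lambda\times\{\delta_d\}$. \fdem

\section{Application to trees with offspring numbers $1$ and $d$}

Let $d\geq16$ and $p^\eps=(1-\eps)\delta_d+\eps\delta_1$. The real points of a pluripolar set have Lebesgue measure zero, and a polar subset of $\C$ has Hausdorff dimension zero. So Theorem 1.2 and the example of Section 1 follow from Theorem 1.1, Proposition 6.2 and the next statement.

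\head{Proposition 7.1.} {\it No holomorphic function near $(1,0)\in\C^2$ equals $v(\lambda,p^\eps)$ for all nearby real $\lambda\geq1$ and $\eps\geq0$.}

\medskip
The coefficient of $\eps^k$ in the speed involves only trees with boundedly many unary vertices. We first locate the poles attached to such trees.

\subsection{Trees with finitely many defects}

A {\it rooted configuration} is a rooted tree in which finitely many vertices, called {\it defects}, have one child, and all the others have $d$ children. Its conductance is a rational function of $\lambda$. It is obtained from (R) by giving the value $\beta_*=1-\lambda/d$ to the subtrees without defects.

An {\it unrooted configuration} is obtained from the $(d+1)$-regular tree $\mathbb T$ by inserting $\ell_e$ vertices, also called defects, on each edge $e$, with $\sum_e\ell_e<\infty$. Joining $2$ or $d+1$ rooted configurations to a new vertex produces an unrooted one.

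Fix a large integer $k$. An unrooted configuration is {\it ordinary} if $\sum_e\ell_e\leq k+1$ and $\max_e\ell_e\leq k$. Among the configurations with at most $k+1$ defects, this excludes only the one with $k+1$ defects on a single edge. Set
$$\kappa=\frac{\pi}{k+2},\qquad \cE(h)=\sum_{\{x,x'\}\ {\rm edge}}|h(x)-h(x')|^2 .$$

\noindent{\bf Lemma 7.2.} {\it If $k$ is large, then $\cE(h)\geq\kappa^2\|h\|_2^2$ for every $h\in\ell^2$ on every ordinary configuration.}

\pf Write $\max_e\ell_e=k+1-j$, with $1\leq j\leq k+1$. We may assume that $h$ is real and finitely supported. Write $h=h_0+h_1$, where $h_1$ equals $h$ on $\mathbb T$ and is affine along each subdivided edge. Then $\cE(h)=\cE(h_0)+\cE(h_1)$.

The function $h_0$ vanishes on $\mathbb T$. The first Dirichlet eigenvalue of a path with $n$ edges is $4\sin^2(\pi/2n)$. Hence
$$\|h_0\|_2^2\leq\Big(\frac{(k+2-j)^2}{\pi^2}+\frac14\Big)\cE(h_0).$$

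The Laplacian of $\mathbb T$ is bounded below by $(\sqrt d-1)^2$, and $\ell_e+1\leq k+1$. Hence
$$\sum_{x\in\mathbb T}h_1(x)^2\leq\frac{k+1}{(\sqrt d-1)^2}\,\cE(h_1).$$

Let $x$ be an endpoint of $e$. Consider the unit flow from $x$ to infinity that avoids $e$ and splits equally at each vertex of $\mathbb T$. Its energy is at most $(d-1)^{-1}+d^{-2}\sum_{e'\neq e}\ell_{e'}$. By the Cauchy-Schwarz inequality, $h_1(x)^2$ is at most this number times $\cE(h_1)$. The same bound then holds at the defects of $e$. Since $\sum_{e\neq e'}\ell_e\ell_{e'}\leq2j(k+1)$, we get
$$\sum_{x\ {\rm defect}}h_1(x)^2\leq(k+1)\Big(\frac1{d-1}+\frac{2j}{d^2}\Big)\cE(h_1).$$

Combining these bounds with the triangle and Cauchy-Schwarz inequalities gives $\|h\|_2^2\leq B_j\,\cE(h)$, where
$$B_j=\frac{(k+2-j)^2}{\pi^2}+\frac14+(k+1)\Big(\frac1{(\sqrt d-1)^2}+\frac1{d-1}+\frac{2j}{d^2}\Big).$$
This is convex in $j$, so it suffices to consider $j=1$ and $j=k+1$. For $d\geq16$, the last bracket at $j=1$ is less than $0.19$, while $2/\pi^2>0.2$. So $B_1\leq\kappa^{-2}$ for large $k$. Finally $B_{k+1}\sim2k^2/d^2$, which is also less than $\kappa^{-2}$ for large $k$. \fdem

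From now on we write $\lambda=z^2$, with $z$ close to $1$.

\head{Lemma 7.3.} {\it Let $r<\kappa$. There is $c>0$ such that the following holds for $|z-1|\leq r$.

\noindent (i) For a rooted configuration with at most $k$ defects, we have $|\beta|\leq1/c$ and $|\lambda+\sum_i\beta_i|\geq c$, where the $\beta_i$ are the conductances of the subtrees of the children of the root.

\noindent (ii) If rooted configurations with conductances $\beta_i$, joined to a new vertex, form an ordinary configuration, then $|\lambda-1+\sum_i\beta_i|\geq c$.}

\pf On an ordinary configuration, consider the Ihara-Bass operator \cite{bass}
$$M(z)=z^2-zA+D-1,$$
where $A$ is the adjacency operator and $D$ is the degree. Orient the tree towards an end, and let $x_*$ be the parent of $x$. For real $z$,
$$\langle M(z)h,h\rangle=\sum_x|zh(x)-h(x_*)|^2\geq0 .$$
So, if $\|h\|_2=1$, the monic quadratic polynomial $\langle M(z)h,h\rangle$ has two conjugate (possibly equal) roots. Its value at $1$ is $\cE(h)$. By Lemma 7.2, both roots are at distance at least $\kappa$ from $1$. Hence
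$$|\langle M(z)h,h\rangle|\geq(\kappa-r)^2\qquad(|z-1|\leq r).$$
It follows that $M(z)$, and its compression to any set of vertices, has an inverse of norm at most $(\kappa-r)^{-2}$.

A rooted configuration with at most $k$ defects is a subtree of an ordinary one. Let $G$ be the diagonal entry, at its root, of the inverse of the compression of $M(z)$ to it. The Schur complement formula gives $1/G=\lambda+\nu-\lambda\sum_iG_i$. So $1-\lambda G$ satisfies (R).

For the $d$-ary tree this forces $\lambda G=\lambda/d$ or $\lambda G=1$. The second case is excluded, because $G\leq(\sqrt d-1)^{-2}<1$ at $z=1$. Hence $\beta=1-\lambda G$ for every such configuration, and $\lambda+\sum_i\beta_i=1/G$. This proves (i). In case (ii), the same formula shows that $\lambda-1+\sum_i\beta_i$ is the reciprocal of a diagonal entry of $M(z)^{-1}$. \fdem

Let $x_a=\phi_\lambda^a(\beta_*)$ be the conductance of a path of $a$ defects followed by a $d$-ary tree. The excluded configuration is accounted for by the rational function
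$$W_k=\sum_{a+b=k}Y_\lambda(x_a+x_b).$$

\noindent{\bf Lemma 7.4.} {\it If $k$ is large, then $W_k$ has a pole $z_k$ with $|z_k-1|<\kappa$.}

\pf Let $\omega=1/Y_\lambda(\beta_*)=\lambda(d-1)/(d-\lambda)$. By (\ref{conj}), $1/Y_\lambda(x_a)=\lambda^a\omega$, that is, $x_a=(1-\lambda)/(1-\lambda^a\omega)$. Therefore
$$W_k=k+1+\frac{\sum_{a+b=k}(1-\lambda^a\omega)(1-\lambda^b\omega)}{1-\lambda^k\omega^2}.$$
With $\lambda=e^s$, we have $ks+2\log\omega=k's+O(s^2)$, where $k'=k+2+2/(d-1)$ and the error term does not depend on $k$. By Rouch\'e's theorem, the denominator vanishes at some $s=2\pi i/k'+O(k^{-3})$. The point $z_k=e^{s/2}$ satisfies
$$|z_k-1|=\pi/k'+O(k^{-3})<\kappa.$$
At this point the numerator equals
$$2(k+1)-2\omega\,\frac{\lambda\omega^{-2}-1}{\lambda-1}=2(k+1)+O(1),$$
which is not zero. \fdem

\subsection{The Taylor coefficients in $\eps$}

For real $\lambda\in(1,2)$, the proof of Proposition 6.1 gives expansions at $\eps=0$:
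$$\mu_{\lambda,p^\eps}=\sum_j\eps^ja_j\quad\mbox{in }\cB_{\pi/2},\qquad y_n(\lambda,p^\eps)=\sum_j\eps^jy_{n,j}(\lambda).$$
Choose $r$ with $|z_k-1|<r<\kappa$ such that none of the functions $\lambda-1+x_a+x_b$, $a+b=k$, vanishes on the circle $|z-1|=r$. This is possible because they are nonzero rational functions. Let $\Delta$ be the disc $|z-1|<r$.

\head{Lemma 7.5.} {\it The functions $y_{d+1,j}$, $j\leq k$, and $y_{2,k}-W_k$ extend holomorphically from $z\in(1,1+r)$ to $\Delta$.}

\medskip
We admit this lemma for now and conclude.

\medskip\noindent{\it Proof of Proposition 7.1.} By (\ref{speed}),
$$v=\frac{(1-\lambda)\rho+d-\lambda}{(1+\lambda)\rho+d+\lambda},\qquad \rho=\frac{(d+1)\,\eps\,y_2}{2(1-\eps)\,y_{d+1}}.$$
Suppose that $v$ extends holomorphically near $(1,0)$. Then so does
$$\rho=\frac{d-\lambda-(d+\lambda)v}{(1+\lambda)v-1+\lambda},$$
since the denominator equals $2(d-1)/(d+1)$ at $(1,0)$. Moreover $\rho$ vanishes on $\eps=0$. Hence $y_2=Q\,y_{d+1}$ for real parameters, where $Q=\sum_jQ_j(\lambda)\eps^j$ is holomorphic on a bidisc. Thus
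$$y_{2,k}=\sum_{j=0}^kQ_j\,y_{d+1,k-j}.$$
The $Q_j$ are all holomorphic on one disc around $\lambda=1$, so they are holomorphic on $\Delta$ when $k$ is large. By Lemma 7.5, $W_k$ is then holomorphic on $\Delta$. This contradicts Lemma 7.4. \fdem

\noindent{\it Proof of Lemma 7.5.} We approximate by finite sums, and we bound these on $\partial\Delta$.

\smallskip\noindent{\it Step 1: truncation.} Allow defects only in the generations less than $n$. The law of the conductance is then given by
$$\mu^{(0)}=\delta_{\beta_*},\qquad \mu^{(n+1)}=\Phi_\lambda\big((1-\eps)(\mu^{(n)})^{*d}+\eps\mu^{(n)}\big).$$
Let $a_j^{(n)}$ be the coefficient of $\eps^j$ in $\mu^{(n)}$. It is a finite integer combination of Dirac masses at the conductances of rooted configurations with at most $j$ defects. For $j\leq k$ it therefore makes sense on $\overline\Delta$, by Lemma 7.3(i). If $n\geq j$, the path of $j$ defects has coefficient $1$ in it.

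We have $a_0^{(n)}=\delta_{\beta_*}$. For $j\geq1$, the measure $a_j^{(n)}$ has mass zero, and
\begin{equation}\label{rec}
a_j^{(0)}=0,\qquad a_j^{(n+1)}=d\,\psi_*a_j^{(n)}+b_j^{(n)}.
\end{equation}
Here $b_j^{(n)}$ has mass zero. It is a signed sum, of a form independent of $n$, of the term $\Phi_\lambda a_{j-1}^{(n)}$ and of terms
$$\Phi_\lambda\big(a^{(n)}_{j_1}*\cdots*a^{(n)}_{j_d}\big),\qquad \max_i j_i<j,\quad \textstyle\sum_i j_i\leq j.$$

For real $\lambda\in(1,2)$, the $a_j$ solve the stationary version of (\ref{rec}). The operator $d\,\psi_*$ has spectral radius less than $1$ on $\cB^0_{\pi/2}$, by the example of Section 3. By induction on $j$, we get $a_j^{(n)}\to a_j$. So the coefficients $y^{(n)}_{d+1,j}$ and $y^{(n)}_{2,k}$ of the truncated model converge to $y_{d+1,j}$ and $y_{2,k}$ on $(1,1+r)$.

\smallskip\noindent{\it Step 2: a bound independent of $n$.} Let $V_j=V_j(z)$ be the set of conductances of the rooted configurations with at most $j$ defects. Consider a family of finitely supported measures $a$, indexed by $n$ and by $z\in\partial\Delta$. We say that it is {\it controlled by} sets $V=V(z)$ if $a$ is supported in $V$ and if, for every $\delta>0$, there is $C_\delta$ such that
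$$|a(g)|\leq C_\delta\sup_{V^\delta}|g|$$
for all $n$, all $z$, and all $g$ holomorphic on the $\delta$-neighbourhood $V^\delta$ of $V$. Two rules are immediate.

\smallskip
\noindent - If $a$ and $a'$ are controlled by $V$ and $V'$, then $a*a'$ is controlled by $V+V'$.\\
- If $a$ is controlled by $V$, and $V$ stays uniformly away from $-\lambda$, then $\Phi_\lambda a$ is controlled by $\phi_\lambda(V)$.
\smallskip

We claim that $a_j^{(n)}$ is controlled by $V_j$ for $j\leq k$. This is clear for $j=0$. Assume it for the indices less than $j$. By the two rules and Lemma 7.3(i), $b_j^{(n)}$ is controlled by $V_j$. So is $\psi^i_*b_j^{(n)}$ for each fixed $i$, since $\psi(V_j)\subset V_j$.

Join a configuration of conductance $x\in V_j$ and $d$ trees without defects to a new vertex. Lemma 7.3(ii) gives $|x+d-1|\geq c$. By (\ref{psi}), for all large $i$, the map $\psi^i$ sends $V_j^{c/2}$ to within $C(|\lambda|/d^2)^i$ of $\beta_*\in V_j$. Since $b_j^{(n)}$ has mass zero, for $i$ large depending on $\delta$ we get
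$$|b_j^{(n)}(g\circ\psi^i)|=|b_j^{(n)}(g\circ\psi^i-g(\beta_*))|\leq C_\delta\,(|\lambda|/d^2)^i\sup_{V_j^\delta}|g|.$$
Now $a_j^{(n)}=\sum_{i<n}d^i\,\psi^i_*b_j^{(n-1-i)}$ by (\ref{rec}), and $|\lambda|<d$. This proves the claim.

\smallskip\noindent{\it Step 3: conclusion.} We have
$$y^{(n)}_{d+1,j}=\sum_{j_0+\cdots+j_d=j}\big(a^{(n)}_{j_0}*\cdots*a^{(n)}_{j_d}\big)(Y_\lambda),\qquad
y^{(n)}_{2,k}=\sum_{i=0}^k\big(a^{(n)}_i*a^{(n)}_{k-i}\big)(Y_\lambda).$$
The only pole of $Y_\lambda$ is at $1-\lambda$.

For $j\leq k$, every configuration occurring in the first sum is ordinary. In the second sum the new vertex is itself a defect. The only terms that are not ordinary come from the pairs of paths $(x_i,x_{k-i})$, and for $n\geq k$ they add up to $W_k$. By Lemma 7.3, the rational functions $y^{(n)}_{d+1,j}$ and $y^{(n)}_{2,k}-W_k$ thus have no pole in $\overline\Delta$.

On $\partial\Delta$, the sets $V_{j_0}+\cdots+V_{j_d}$ and $V_i+V_{k-i}$ stay uniformly away from $1-\lambda$, by Lemma 7.3(ii) and the choice of $r$. By Step 2, these rational functions are bounded on $\partial\Delta$, uniformly in $n$. By the maximum principle the same bound holds on $\Delta$. They converge on $(1,1+r)$ by Step 1, so Vitali's theorem gives the holomorphic extensions. \fdem

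\end{document}
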